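\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[round]{natbib}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}

\def\Pr{\mathop{\mathrm{I\!P}}\nolimits}
\newcommand{\Ex}{\mathop{\mathrm{I\!E}}\nolimits}
\newcommand{\Arcs}{\mathcal{A}}
\newcommand{\lo}{{\rm lo}}
\newcommand{\hi}{{\rm hi}}

\begin{document}

\title{Dominating Almost All Travelling Salesman Tours\\
	via Balanced Designs and Cycle Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how well a tour computed in polynomial time can rank among all $(n-1)!$ tours of a travelling salesman instance with arbitrary weights. For every constant $C$ we give a deterministic polynomial-time algorithm whose output is beaten by at most a fraction $\exp(-C \log^2 n)$ of all tours. This answers the question of Alon, Gutin and Krivelevich whether a constant domination ratio is attainable. To our knowledge, the best earlier ratios for arbitrary weights were of order $1/n$. Under the Exponential Time Hypothesis, the order $\log^2 n$ in the exponent is optimal, even for symmetric weights in $\{0,1\}$.
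\end{abstract}

\paragraph{AMS subject classifications:}
90C27, 68W25, 60C05.

\paragraph{Key words:}
Assignment problem, balanced incomplete $U$-statistic, domination ratio, Feller coupling, travelling salesman problem.

%=======================
\section{Introduction}
\label{sec:introduction}
%=======================

Performance guarantees for the travelling salesman problem (TSP) are a classical subject of combinatorial optimization. We consider the problem in its general form. Let $V = \{1,\ldots,n\}$ with $n \ge 3$, let $\Arcs$ be the set of all arcs $(u,v)$ with different $u,v \in V$, and let $w : \Arcs \to \mathbb{Z}$ be arbitrary. A tour $H$ is the arc set of a directed cycle through all vertices, and its length is $w(H) := \sum_{a \in H} w(a)$. Unless $\mathrm{P} = \mathrm{NP}$, the minimal length cannot be approximated within a constant factor in polynomial time \citep{SG}. \citet{GP} proposed to judge a tour by its position among all tours instead. With a uniformly distributed random tour $T$, let
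\[
	r(H) \ := \ \Pr \bigl( w(T) < w(H) \bigr) .
\]
The domination ratio of an algorithm is the infimum of $1 - r(H)$ over all instances with $n$ vertices, where $H$ is its output. For symmetric $w$, directed and undirected tours give the same value $r(H)$, so the symmetric TSP is a special case.

The greedy algorithm may return the unique worst tour \citep{GYZ}. A domination ratio of order $1/n$ is achieved by constructing a tour of at most average length; see \citet{GY}, \citet{PMK} and the earlier work of Rublineckii and Sarvanov discussed there. \citet{AGK} obtained much larger ratios for several other problems and asked whether a deterministic polynomial-time algorithm for the TSP can have a ratio bounded away from zero. For symmetric weights in $\{0,1\}$, \citet{KOP} achieved the ratio $1 - O(n^{-1/29})$. They also showed that the Exponential Time Hypothesis (ETH) rules out the ratio $1 - \exp(-(\log n)^{C})$ for some constant $C$. For arbitrary weights we know of no improvement on the order $1/n$.

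Our aim is to close the gap between these bounds. We show that for arbitrary weights and any fixed $C > 0$, a tour with
\[
	r(H) \ \le \ \exp(- C \log^2 n)
\]
can be computed deterministically in polynomial time. Under ETH, the constant $C$ cannot be replaced with any function tending to infinity. The guarantee is also stronger than that of random search, because the best of polynomially many random tours has in general a value $r(H)$ which is only polynomially small.

The approach comes from the analysis of balanced incomplete $U$-statistics by \citet{DN}. The length of a random tour is their statistic
\[
	\sum_{i=1}^n w \bigl( \Pi(i), \Pi(i+1) \bigr) ,
\]
where $\Pi$ is a random permutation and $\Pi(n+1) := \Pi(1)$. They treat it in two steps. Since the cyclic design is balanced, the additive part of the kernel contributes the same amount for every $\Pi$ and can be split off. Then a coupling based on \citet{Feller} replaces the random cycle with an unrestricted random permutation, which leads to a statistic of the type studied by \citet{Hoeffding}. We use both steps, but we choose the additive part by linear programming duality instead of orthogonal projection. The remaining kernel is then nonnegative and vanishes along a permutation. After a truncation, almost every tour has at least $90\%$ of the average cost, whereas merging the cycles of that permutation costs at most about $75\%$ of it. The part above the truncation level is not concentrated. For that part we compute a lower bound which is valid for almost all tours, and we construct a tour which does not exceed it.

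Several ingredients are familiar in optimization. Patching an optimal assignment into a tour was analyzed by \citet{Karp} for random weights. The invariance under additive terms is classical and is used, for instance, by \citet{GPa}. Conditional expectations were applied to tours by \citet{GY}. A separate treatment of vertices with many expensive edges appears in \citet{KOP}, and our hardness proof follows their padding idea. Finally, we use the colour coding method of \citet{AYZ}; see \citet{JKN} for a related application to Hamiltonian cycles in dense graphs.

Section~\ref{sec:tours} introduces reduced costs and two ways of building cheap tours. Section~\ref{sec:results} contains the algorithm and the main results, and Section~\ref{sec:examples} illustrates them with two examples. The proofs are given in Section~\ref{sec:proofs}, with two auxiliary results in Appendix~\ref{sec:appendix}.

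%=======================
\section{Tours and Their Costs}
\label{sec:tours}
%=======================

For $f : \Arcs \to \mathbb{R}$ and $S \subset \Arcs$ we write $f(S) := \sum_{a \in S} f(a)$. A cycle cover is a set $\{(u,\sigma(u)) : u \in V\}$, where $\sigma$ is a permutation without fixed points. A path system is the arc set, possibly empty, of a family of vertex-disjoint directed paths. Running times count arithmetic operations and comparisons. All numbers involved have bit length polynomial in the size of the input. Logarithms without subscript are natural.

%-----------------------
\subsection{Balance and reduced costs}
%-----------------------

Each vertex $u$ has two \emph{ports}, its exit $u^+$ and its entrance $u^-$. The arc $(u,v)$ uses the ports $u^+$ and $v^-$. A tour is balanced in the sense that it uses each of the $2n$ ports exactly once. Hence, for any function $\varphi$ on the ports, the costs
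\[
	c(u,v) \ := \ w(u,v) - \varphi(u^+) - \varphi(v^-)
\]
satisfy $c(H) = w(H) - \sum_y \varphi(y)$ for all tours $H$, and
\begin{equation}
\label{eq:invariance}
	r(H) \ = \ \Pr \bigl( c(T) < c(H) \bigr) .
\end{equation}
Cycle covers are the perfect matchings between exits and entrances by arcs in $\Arcs$. The Hungarian method \citep{Kuhn,EK} finds such a matching of minimal weight, together with an optimal dual solution, in $O(n^3)$ operations. That is, it yields a cycle cover $C_0$ and an integer-valued $\varphi$ such that
\begin{equation}
\label{eq:reduced}
	c \ge 0 \ \ \text{on} \ \Arcs
	\quad\text{and}\quad
	c = 0 \ \ \text{on} \ C_0 .
\end{equation}
From now on, $c$ and $C_0$ are chosen in this way.

%-----------------------
\subsection{Patching a cycle cover}
%-----------------------

For any $h : \Arcs \to \mathbb{R}$ we have $\Ex h(T) = h(\Arcs)/(n-1)$. In the situation \eqref{eq:reduced}, this average can be beaten by a constant factor.

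\begin{Proposition}
\label{prop:patching}
Let $n \ge 6$, and let $h : \Arcs \to \mathbb{Z}$ be nonnegative with $h = 0$ on $C_0$. In $O(n^3)$ operations one can find a tour $H$ such that
\[
	h(H) \ \le \ \frac{3}{4} \cdot \frac{h(\Arcs)}{n-3} .
\]
\end{Proposition}

%-----------------------
\subsection{Truncation and prices of ports}
\label{subsec:prices}
%-----------------------

Let $L$ be an integer with $1 \le L \le n/10^4$, and set $M := 1600 L$ and $D := M + 4$.

\paragraph{Truncation.}
Let $\alpha$ be the $(Ln)$-th largest and $\beta$ the $(100Ln)$-th largest of the numbers $c(a)$, $a \in \Arcs$, counted with multiplicity. Thus $\alpha \ge \beta \ge 0$, and
\begin{equation}
\label{eq:thresholds}
	\#\{c > \alpha\} < Ln \le \#\{c \ge \alpha\} ,
	\qquad
	\#\{c > \beta\} < 100 Ln \le \#\{c \ge \beta\} .
\end{equation}
For any nonnegative function $f$ let $f^\lo := \min(f,\alpha)$ and $f^\hi := f - f^\lo$. By \eqref{eq:thresholds},
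\begin{equation}
\label{eq:mu}
	\mu \ := \ n^{-1} c^\lo(\Arcs) \ \ge \ \max(L\alpha, \, 100 L \beta) .
\end{equation}

\paragraph{Heavy and light ports.}
A port is \emph{heavy} if it is used by more than $n/8$ arcs of cost greater than $\beta$, and \emph{light} otherwise. By \eqref{eq:thresholds}, there are at most $800L = M/2$ heavy exits and at most $M/2$ heavy entrances.

\paragraph{Prices.}
For each port $y$ we sort the $n-1$ arcs using $y$ by increasing cost, breaking ties arbitrarily. The first $D$ of them form the \emph{shortlist} of $y$. The \emph{price} $\theta(y)$ is the cost of the $D$-th one. Since $D \le n - 1 - n/8$,
\begin{equation}
\label{eq:light}
	\theta(y) \le \beta
	\quad\text{and}\quad
	\theta^\hi(y) = 0
	\quad\text{for every light port} \ y .
\end{equation}
The next result says that any arc of a tour can be traded for the prices of its two ports and a small surcharge.

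\begin{Proposition}
\label{prop:repair}
Given a tour $H_0$ and a set $S \subset H_0$, one can find in $O(n^3)$ operations a tour $H$ such that
\[
	c(H) \ \le \ c(H_0 \setminus S)
		+ \sum_{(u,v) \in S} \bigl( \theta(u^+) + \theta(v^-) + 9\beta \bigr) .
\]
\end{Proposition}

%=======================
\section{Domination Ratios and Running Times}
\label{sec:results}
%=======================

The input of the algorithm consists of $w$ and an integer $t \ge \log n$. Let $\ell := \lfloor \log_2(n/t) \rfloor$. If $\ell < 120$, we compute an optimal tour by the dynamic program of \citet{HK}, which takes $O(n^2 2^n)$ operations. Otherwise we set
\[
	L \ := \ 10^4 t
	\quad\text{and}\quad
	K \ := \ \lceil 6t/\ell \rceil ,
\]
so that $L \le n/10^4$ and $K \le t$, and we proceed in five stages.

\begin{enumerate}
\item Compute $c$ and $C_0$ as in \eqref{eq:reduced}, and the quantities of Section~\ref{subsec:prices}.

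\item Among all path systems with at most $K$ arcs, find a minimizer $F$ of
\[
	\Omega(F) \ := \ c^\hi(F) + \sum_{y \ \text{not used by} \ F} \theta^\hi(y) .
\]

\item Let $H_1$ be the tour which Proposition~\ref{prop:patching} provides for
\[
	h(u,v) \ := \ \begin{cases}
		c(u,v) & \text{if} \ c(u,v) \le \alpha , \\
		\theta^\lo(u^+) + \theta^\lo(v^-) + 9\beta & \text{if} \ c(u,v) > \alpha .
	\end{cases}
\]
By \eqref{eq:reduced}, this function is nonnegative and vanishes on $C_0$.

\item Delete the endpoints of all arcs in $F$ from $H_1$ one by one, each time joining the predecessor to the successor. Replace one arc of the remaining cycle with a detour through all paths of $F$. This gives a tour $H_2 \supset F$. If $F = \emptyset$, let $H_2 := H_1$.

\item Apply Proposition~\ref{prop:repair} to $H_2$ and $S := \{a \in H_2 \setminus F : c(a) > \alpha\}$, and return the resulting tour $H$.
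\end{enumerate}

\begin{Theorem}
\label{thm:upper}
For arbitrary weights $w$ and any integer $t \ge \log n$, the algorithm returns a tour $H$ with
\[
	r(H) \ \le \ e^{-t} .
\]
It is deterministic and takes $O(n^3) + 2^{O(\kappa)} n^2 \log n$ operations, where
\[
	\kappa \ := \ \frac{t}{\log(2 + n/t)} ,
\]
and the implied constants are absolute. In particular, for every fixed $C > 0$, the domination ratio $1 - \exp(-C \log^2 n)$ is attainable in polynomial time. For sufficiently small $C > 0$, it is attainable with $O(n^3)$ operations.
\end{Theorem}

We have not tried to optimize the constants, and they are far too large for practical use. The orders of magnitude, however, cannot be improved under a standard assumption. Recall that ETH asserts the existence of a number $\eta > 0$ such that 3-SAT with $N$ variables cannot be decided deterministically in time $O(2^{\eta N})$.

\begin{Theorem}
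\label{thm:lower}
Suppose that ETH holds. Then the following statements about deterministic algorithms are true, even if $w$ is required to be symmetric with values in $\{0,1\}$.

\noindent
{\rm (a)} If $g(n) \to \infty$, then no polynomial-time algorithm has domination ratio at least $1 - \exp(- g(n) \log^2 n)$ for all large $n$.

\noindent
{\rm (b)} For some $\eta > 0$, no algorithm guarantees $r(H) \le e^{-t}$ in time $2^{\eta\kappa} n^{O(1)}$ for all $n$ and all integers $t \ge \log n$.
\end{Theorem}

Thus, under ETH, the fractions of better tours which polynomial-time algorithms can guarantee end at $\exp(-\Theta(\log^2 n))$. Some hypothesis is needed here, because $\mathrm{P} = \mathrm{NP}$ would allow $r(H) = 0$. Adding $1$ to all weights shows that Theorem~\ref{thm:lower} applies to metric instances too.

%=======================
\section{Two Illustrations}
\label{sec:examples}
%=======================

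In describing what the algorithm does on the following instances, we assume that $\ell \ge 120$.

\paragraph{Beating the average is not enough.}
Take two arcs $a_1, a_2$ with $w(a_1) = 2n$ and $w(a_2) = 1$, and let all other weights be zero. Then $\Ex w(T) > 2$. A tour $H$ containing $a_2$ but not $a_1$ has less than half the average length, and yet $r(H) \ge 1 - 2/(n-1)$. So Proposition~\ref{prop:patching} alone does not lead beyond the order $1/n$. In our algorithm one may take $c = w$. Then $\alpha = \beta = 0$, all prices vanish, and Stage~5 returns a tour of length zero.

\paragraph{A small hard instance inside a large one.}
Let $G$ be an undirected graph with vertex set $U \subset V$, where $2 \le m := \# U \le n-2$. Define
\begin{equation}
\label{eq:padding}
	w(u,v) \ := \ \begin{cases}
		0 & \text{if} \ \{u,v\} \ \text{is an edge of} \ G, \ \text{or if} \ u,v \not\in U , \\
		1 & \text{otherwise} .
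	\end{cases}
\end{equation}
Suppose for this illustration that $m \le K$ and that $G$ has a perfect matching. Again one may take $c = w$, and $\alpha = \beta = 0$. The $2m$ ports of $U$ have price $1$, and all others have price $0$. If a path system $F$ has $k_0$ arcs along edges of $G$ and $k_1$ further arcs within $U$, then $\Omega(F) = 2m - 2k_0 - k_1$. Hence the minimum in Stage~2 equals $2$ if and only if $G$ has a Hamiltonian path. This explains why Stage~2 takes time exponential in $K$.

%=======================
\section{Proofs}
\label{sec:proofs}
%=======================

\begin{proof}[\bf Proof of Proposition~\ref{prop:patching}]
We first cut $C_0$ into paths and then join these paths. Set $h(u,u) := 0$ for $u \in V$.

\textbf{Step~1.}
Every cycle of $C_0$ has at least two arcs, so its arcs can be partitioned into blocks of size two or three. Altogether this gives $m \ge n/3$ blocks. Choose an arc $(u_i,v_i)$ from the $i$-th block, uniformly and independently for $1 \le i \le m$. Deleting these arcs from $C_0$ leaves $m$ paths, possibly single vertices, which partition $V$. Their last vertices are $u_1,\ldots,u_m$, and their first vertices are $v_1,\ldots,v_m$ in some order. Since $h(u_i,v_i) = 0$,
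\[
	W \ := \ \sum_{i,j=1}^m h(u_i,v_j) \ = \ \sum_{i \ne j} h(u_i,v_j) .
\]
A given arc $(u,v)$ can equal $(u_i,v_j)$ for only one pair $(i,j)$, which is determined by the arcs of $C_0$ leaving $u$ and entering $v$. If $i \ne j$, this happens with probability at most $1/4$. Thus $\Ex W \le h(\Arcs)/4$. The conditional expectation of $W$, given the choices in some of the blocks, can be evaluated in $O(n^2)$ operations. Fixing the choices one at a time without increasing it, we achieve $W \le h(\Arcs)/4$ deterministically.

\textbf{Step~2.}
For a partition of $V$ into $p \ge 2$ paths, let $h(P,Q)$ be the value of $h$ on the arc from the last vertex of the path $P$ to the first vertex of the path $Q$. Let $W_p := \sum_{P \ne Q} h(P,Q)$. Joining the paths in a uniformly random cyclic order adds arcs with expected total value $W_p/(p-1)$.

Let $p \ge 3$, and fix a path $P$. Conditioning on its successor shows that there is a path $Q \ne P$ with
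\[
	h(P,Q) + \frac{W_{p-1}}{p-2} \ \le \ \frac{W_p}{p-1} ,
\]
where $W_{p-1}$ refers to the partition obtained by appending $Q$ to $P$. For each candidate $Q$, the sum $W_{p-1}$ arises from $W_p$ by dropping $O(p)$ terms, so $Q$ is found in $O(n^2)$ operations. For $p = 2$, closing the tour adds exactly $W_2$.

We start from the $m$ paths of Step~1. The function $h$ vanishes on their arcs, and $W_m \le W$. Hence we arrive at a tour $H$ with
\[
	h(H) \ \le \ \frac{W}{m-1} \ \le \ \frac{h(\Arcs)}{4 (n/3 - 1)} . \qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:repair}]
We call an arc $a$ \emph{removable at charge} $\gamma \ge 0$ if for every tour $H \ni a$ one can find, in $O(n^2)$ operations, a set $B \subset \Arcs$ with $c(B) \le \gamma$ and a tour contained in $(H \setminus \{a\}) \cup B$.

\textbf{Step~0.}
Suppose that the arcs $a_1,\ldots,a_k$ of a tour $H$ are removable at charges $\gamma_1,\ldots,\gamma_k$. We process them in this order, and we skip $a_i$ if it does not belong to the current tour. By induction, the final tour is contained in
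\[
	\bigl( H \setminus \{a_1,\ldots,a_k\} \bigr) \cup B
	\quad\text{for a set} \ B \ \text{with} \ c(B) \le \gamma_1 + \cdots + \gamma_k .
\]
Since $c \ge 0$ and $\# S \le n$, it suffices to prove that every arc $(u,v)$ is removable at charge $\theta(u^+) + \theta(v^-) + 9\beta$.

So let $H \ni (u,v)$ be a tour, and write $H \setminus \{(u,v)\}$ as a path $x_1,\ldots,x_n$ with $x_1 = v$ and $x_n = u$. For $1 \le i < j \le n-1$ let $H_{ij}$ be the tour which visits the vertices in the cyclic order
\[
	x_1,\ldots,x_i, \ \ x_{j+1},\ldots,x_n, \ \ x_{i+1},\ldots,x_j .
\]
It consists of arcs from $H \setminus \{(u,v)\}$ and the three arcs
\begin{equation}
\label{eq:three.arcs}
	(x_i,x_{j+1}), \quad (u,x_{i+1}), \quad (x_j,v) .
\end{equation}

\textbf{Step~1.}
If $u^+$ and $v^-$ are both light, then $(u,v)$ is removable at charge $3\beta$. Indeed, by \eqref{eq:thresholds}, the first arc in \eqref{eq:three.arcs} costs more than $\beta$ for fewer than $100Ln \le n^2/100$ pairs $(i,j)$. The second does so for at most $n/8$ values of $i$, and the third for at most $n/8$ values of $j$. Since $n \ge 10^4$,
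\[
	\frac{n^2}{100} + \frac{n^2}{8} + \frac{n^2}{8} \ < \ \binom{n-1}{2} .
\]
Thus a search through all pairs finds one for which each of the three arcs costs at most $\beta$.

\textbf{Step~2.}
Now let $(u,v)$ be arbitrary. Call $i \in \{1,\ldots,n-1\}$ \emph{good} if both ports of $(x_i,x_{i+1})$ are light. Each heavy port is used by only one arc of $H$, so at most $M$ of these indices fail to be good. Let $p$ be the smallest and $q$ the largest good index.

The shortlist of $u^+$ consists of arcs $(u,x_{i+1})$ with $M+4$ different indices $i \in \{0,\ldots,n-2\}$. Discarding $0$, $q$ and the indices which are not good removes at most $M+2$ of them. We choose a remaining index $i$. The shortlist of $v^-$ consists of arcs $(x_j,v)$ with $M+4$ different indices $j \in \{2,\ldots,n\}$. Discarding $n$, $p$, $i$ and the indices which are not good removes at most $M+3$ of them. We choose a remaining index $j$. Then
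\[
	c(u,x_{i+1}) \ \le \ \theta(u^+)
	\quad\text{and}\quad
	c(x_j,v) \ \le \ \theta(v^-) .
\]

If $i < j$, let $H' := H_{ij}$. If $j < i$, then $p < j < i < q$, and the three paths
\[
	(x_{p+1},\ldots,x_j,x_1,\ldots,x_p), \quad
	(x_{j+1},\ldots,x_i), \quad
	(x_{q+1},\ldots,x_n,x_{i+1},\ldots,x_q)
\]
partition $V$. We join them to a tour $H'$ by means of the arcs $(x_p,x_{j+1})$, $(x_i,x_{q+1})$ and $(x_q,x_{p+1})$.

In both cases, $H'$ consists of arcs from $H \setminus \{(u,v)\}$, the two arcs $(u,x_{i+1})$ and $(x_j,v)$, and at most three further arcs. The latter have only light ports, because $i,j,p,q$ are good. By Steps~0 and 1, they can be removed at total charge $9\beta$. This proves the claim.
\end{proof}

\paragraph{Two tail bounds for random tours.}
For Theorem~\ref{thm:upper} we need to know that a random tour rarely contains many arcs of a small set, and rarely contains much less than its share of a large set.

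\begin{Proposition}
\label{prop:tails}
{\rm (a)} For $R \subset \Arcs$ and integers $1 \le K < n$,
\[
	\Pr \bigl( \#(T \cap R) \ge K \bigr) \ \le \ \Bigl( \frac{e \, \# R}{K (n-K)} \Bigr)^K .
\]
{\rm (b)} In the setting of Section~\ref{subsec:prices},
\[
	\Pr \bigl( c^\lo(T) < 0.9 \mu \bigr) \ \le \ 3 n^2 e^{-L/1640} .
\]
\end{Proposition}

\begin{proof}[\bf Proof of Proposition~\ref{prop:tails}]
A set of $K < n$ arcs lies in a tour only if it is a path system. In that case, contracting its arcs shows that it lies in exactly $(n-1-K)!$ tours. So it is contained in $T$ with probability at most $(n-K)^{-K}$. Part~(a) follows from a union bound and $\binom{\# R}{K} \le (e\,\#R/K)^K$.

For part~(b) we use the coupling of Section~\ref{subsec:coupling}. It provides a uniformly distributed permutation $\sigma$ of $V$ and a random variable $Z$ with $\Ex 2^Z = n+1$ such that all but at most $Z$ of the pairs $(u,\sigma(u))$ belong to $T$. For $0 \le s < \alpha$ let
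\[
	G_s := \{a \in \Arcs : c(a) > s\} , \quad
	N_s := \# G_s / n , \quad
	X_s := \# \bigl\{ u \in V : (u,\sigma(u)) \in G_s \bigr\} .
\]
Then $\Ex X_s = N_s \ge L$ by \eqref{eq:thresholds}, and $\#(T \cap G_s) \ge X_s - Z$.

Proposition~1.1 of \citet{Chatterjee} states that for numbers $b_{uv} \in [0,1]$, the sum $X = \sum_{u} b_{u,\sigma(u)}$ satisfies
\[
	\Pr \bigl( |X - \Ex X| \ge x \bigr)
	\ \le \ 2 \exp \Bigl( - \frac{x^2}{4 \Ex X + 2x} \Bigr)
	\quad\text{for} \ x > 0 .
\]
With $x = N_s/20$ this gives $\Pr(X_s \le 0.95 N_s) \le 2 e^{-L/1640}$. There are at most $n^2$ different sets $G_s$. Moreover, by Markov's inequality,
\[
	\Pr(Z \ge L/20) \ \le \ (n+1) 2^{-L/20} \ \le \ n^2 e^{-L/1640} .
\]
Hence, outside an event of probability at most $3n^2 e^{-L/1640}$, we have $\#(T \cap G_s) \ge 0.9 N_s$ for all $s \in [0,\alpha)$. In that case,
\[
	c^\lo(T) \ = \ \int_0^\alpha \#(T \cap G_s) \, ds
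	\ \ge \ 0.9 \int_0^\alpha N_s \, ds \ = \ 0.9 \mu . \qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:upper}]
After bounding the running time, we compare both $c(H)$ and $c(T)$ with the number $\Omega(F) + 0.9\mu$.

\textbf{Step~0.}
If $\ell < 120$, then $n/t$ is bounded, so $n = O(\kappa)$. The exact algorithm then has the stated running time and gives $r(H) = 0$. From now on let $\ell \ge 120$. Since $t \ge \log n \ge \ell \log 2$, we have $K = O(t/\ell) = O(\kappa)$. Stages~1, 3, 4 and 5 take $O(n^3)$ operations. A path system $F'$ uses no port twice, so
\[
	\Omega(F') \ = \ \sum_y \theta^\hi(y)
		+ \sum_{(u,v) \in F'} \bigl( c^\hi(u,v) - \theta^\hi(u^+) - \theta^\hi(v^-) \bigr) .
\]
Thus Stage~2 minimizes a sum of arc weights. By Section~\ref{subsec:colour}, it takes $2^{O(K)} n^2 \log n$ operations.

\textbf{Step~1.}
We show that $h(H_1) \le 0.84 \mu$. If $c(a) \le \alpha$, then $h(a) = c^\lo(a)$. There are fewer than $Ln$ other arcs $a$, and these satisfy $c^\lo(a) = \alpha$. By \eqref{eq:light}, such an arc has $h(a) \le \alpha + 10\beta$ if one of its ports is light. At most $(800L)^2$ arcs have two heavy ports, and for these $h(a) \le 2\alpha + 9\beta$. Together with \eqref{eq:mu} and $L/n \le 10^4 \cdot 2^{-120}$, this yields
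\[
	h(\Arcs) \ \le \ n\mu + 10 \beta L n + (800L)^2 \alpha
	\ \le \ n\mu \Bigl( 1 + \frac{1}{10} + \frac{800^2 L}{n} \Bigr)
	\ \le \ 1.11 \, n \mu .
\]
Proposition~\ref{prop:patching} now gives $h(H_1) \le 0.8325 \, \mu n/(n-3) \le 0.84\mu$.

\textbf{Step~2.}
We show that
\begin{equation}
\label{eq:output}
	c(H) \ \le \ \Omega(F) + 0.9 \mu .
\end{equation}
In Stage~4, the deletions create at most $2K$ new arcs, and the detour creates at most $K+1$ new arcs outside $F$. Hence $H_2 \setminus F$ has at most $4K$ arcs outside $H_1$. Since $h \le 11\alpha$ everywhere,
\[
	h(H_2 \setminus F) \ \le \ 0.84 \mu + 44 K \alpha .
\]
By Proposition~\ref{prop:repair} and the definitions of $S$ and $h$,
\[
	c(H) \ \le \ c^\lo(F) + c^\hi(F) + h(H_2 \setminus F)
		+ \sum_{(u,v) \in S} \bigl( \theta^\hi(u^+) + \theta^\hi(v^-) \bigr) .
\]
As $F$ and $S$ are disjoint subsets of the tour $H_2$, the ports in the last sum are distinct and are not used by $F$. So that sum plus $c^\hi(F)$ is at most $\Omega(F)$. Furthermore, $c^\lo(F) \le K\alpha$, and $K \alpha \le t \mu/L = 10^{-4} \mu$ by \eqref{eq:mu}. Altogether $c(H) \le \Omega(F) + 0.8445 \mu$, which proves \eqref{eq:output}.

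\textbf{Step~3.}
Let $R$ consist of the shortlists of all heavy ports and of all arcs with two heavy ports. We claim that
\begin{equation}
\label{eq:high.part}
	c^\hi(T) \ \ge \ \Omega(F)
	\quad\text{whenever} \ \#(T \cap R) \le K .
\end{equation}
In this case $F' := T \cap R$ is a path system with at most $K$ arcs. Let $y$ be a heavy port which is not used by $F'$, and let $a_y$ be the arc of $T$ using $y$. Then $a_y \not\in R$. In particular, $a_y$ is not on the shortlist of $y$, so $c^\hi(a_y) \ge \theta^\hi(y)$. Also, the other port of $a_y$ is light, so different such ports $y$ have different arcs $a_y$. By \eqref{eq:light}, light ports contribute nothing to $\Omega(F')$. Therefore $c^\hi(T) \ge \Omega(F') \ge \Omega(F)$.

\textbf{Step~4.}
We have $\# R \le MD + (M/2)^2 \le 2M^2$ with $M = 1.6 \cdot 10^7 \, t$. Using $K \ge 6t/\ell$, $n - K \ge n/2$ and $t/n \le 2^{-\ell}$, we obtain
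\[
	\frac{e\,\# R}{K(n-K)}
	\ \le \ \frac{2e M^2 \ell}{3 t n}
	\ \le \ 5 \cdot 10^{14} \, \ell \, 2^{-\ell}
	\ \le \ 2^{-\ell/2} ,
\]
where the last inequality holds for all $\ell \ge 120$. By Proposition~\ref{prop:tails}(a) and \eqref{eq:high.part},
\[
	\Pr \bigl( c^\hi(T) < \Omega(F) \bigr)
	\ \le \ 2^{-K\ell/2} \ \le \ 2^{-3t} \ \le \ e^{-t}/2 .
\]
Since $n \le e^t$ and $L/1640 \ge 6t$, Proposition~\ref{prop:tails}(b) gives
\[
	\Pr \bigl( c^\lo(T) < 0.9\mu \bigr) \ \le \ 3 e^{-4t} \ \le \ e^{-t}/2 .
\]
Outside these two events, \eqref{eq:output} implies that $c(T) = c^\hi(T) + c^\lo(T) \ge c(H)$. In view of \eqref{eq:invariance}, this proves $r(H) \le e^{-t}$.

For the last two assertions take $t := \lceil \max(\log n, C \log^2 n) \rceil$. Then $\kappa = (C + o(1)) \log n$, so $2^{O(\kappa)} = n^{O(C)}$ for large $n$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:lower}]
We use a standard consequence of ETH: for some $\eta_0 > 0$, no deterministic algorithm decides in time $O(2^{\eta_0 m})$ whether an undirected graph with $m$ vertices has a Hamiltonian path. This follows from the sparsification lemma of \citet{IPZ} and the usual reductions of linear size; see \citet[Chapter~14]{Cygan}.

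Given such a graph $G$ and $n \ge m+2$, define $w$ by \eqref{eq:padding}. Every tour enters and leaves $U$, so its length is at least $2$. The length equals $2$ if and only if the tour visits $U$ consecutively along a Hamiltonian path of $G$. If such a path exists, then at least $(n-m)!$ tours have length $2$, and
\[
	\frac{(n-m)!}{(n-1)!} \ > \ n^{-m} .
\]
Consequently, a tour $H$ with $r(H) \le n^{-m}$ has length $2$ if and only if $G$ has a Hamiltonian path.

Suppose that an algorithm as in part~(a) exists and runs in time $O(n^b)$, where $b \ge 2$. Fix a rational number $0 < \eta < \eta_0/b$, and set $n := 2^{\lceil \eta m \rceil}$. For large $m$ we have $n \ge m+2$ and $g(n) \log n \ge m$, so the output satisfies $r(H) \le n^{-m}$. This decides the Hamiltonian path problem in time $O(2^{b \eta m})$, a contradiction.

For part~(b) set $n := m^2$ and $t := \lceil m \log n \rceil$. Then $e^{-t} \le n^{-m}$ and $\kappa = (2 + o(1)) m$, so the choice $\eta := \eta_0/3$ leads to the same contradiction.
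\end{proof}

%=======================
\appendix
\section{Auxiliary results}
\label{sec:appendix}
%=======================

%-----------------------
\subsection{Coupling a random tour with a random permutation}
\label{subsec:coupling}
%-----------------------

We recall the construction of \citet[Section~A.1]{DN}, which goes back to \citet{Feller}, and add an exponential moment. Let $\Pi(1),\ldots,\Pi(n)$ be a uniformly random ordering of $V$. The tour $T$ which visits the vertices in this cyclic order is uniformly distributed. Let
\[
	Y_i \ := \ 1 \bigl[ \Pi(i) = \min\{\Pi(i),\ldots,\Pi(n)\} \bigr]
	\quad\text{and}\quad
	Z \ := \ \sum_{i=1}^n Y_i .
\]
Cut the ordering after each position $i$ with $Y_i = 1$, and close every piece to a cycle. This defines a permutation $\sigma$. The ordering is recovered from $\sigma$ by writing each cycle with its smallest element last and listing the cycles by increasing smallest element. Hence $\Pi \mapsto \sigma$ is a bijection, and $\sigma$ is uniformly distributed. If $Y_i = 0$, then $\sigma(\Pi(i)) = \Pi(i+1)$. So at most $Z$ of the pairs $(u,\sigma(u))$ lie outside $T$.

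Given $\Pi(1),\ldots,\Pi(i-1)$, the event $Y_i = 1$ has probability $1/(n+1-i)$. The variables $Y_i$ are therefore independent, and
\[
	\Ex 2^Z \ = \ \prod_{j=1}^n \Bigl( 1 + \frac{1}{j} \Bigr) \ = \ n+1 .
\]

%-----------------------
\subsection{Optimal path systems with few arcs}
\label{subsec:colour}
%-----------------------

Let $f : \Arcs \to \mathbb{Z}$ and $1 \le K \le n/2$. We show by colour coding \citep{AYZ} that $f(F)$ can be minimized over all path systems $F$ with at most $K$ arcs in $2^{O(K)} n^2 \log n$ operations.

\citet{NSS} construct deterministically, in time $2^{O(K)} n \log n$, a family of $2^{O(K)} \log n$ colourings $\chi : V \to \{1,\ldots,2K\}$ such that every set of at most $2K$ vertices is coloured injectively by one of them. Fix a colouring $\chi$. Below, a minimum over the empty set is $\infty$.

For a set $J$ of colours and a vertex $v$ with $\chi(v) \in J$, let $A(J,v)$ be the minimal weight of a path which ends in $v$, has exactly one vertex of each colour in $J$, and has no other vertices. Then $A(\{\chi(v)\},v) = 0$, and for $\# J \ge 2$,
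\[
	A(J,v) \ = \ \min_{u \,:\, \chi(u) \in J \setminus \{\chi(v)\}}
		\bigl( A(J \setminus \{\chi(v)\},u) + f(u,v) \bigr) .
\]
Let $A(J)$ be the minimum of $A(J,v)$ over $v$. Next let $B(J,k)$ be the minimal weight of a path system with $k$ arcs such that $\chi$ maps the set of their endpoints bijectively onto $J$. Then $B(\emptyset,0) = 0$, $B(J,0) = \infty$ for $J \ne \emptyset$, and for $1 \le k \le K$,
\[
	B(J,k) \ = \ \min_{I \subset J \,:\, 2 \le \# I \le k+1}
		\bigl( A(I) + B(J \setminus I, k + 1 - \# I) \bigr) ,
\]
because paths with disjoint sets of colours are vertex-disjoint. Both tables, together with minimizers, are computed in $2^{O(K)} n^2$ operations.

Every finite entry $B(J,k)$ is the weight of an admissible path system. An optimal path system covers at most $2K$ vertices, so it is coloured injectively by some member of the family. Hence the minimum of $B(J,k)$ over all $\chi$, $J$ and $k \le K$ is the required optimum.

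\begin{thebibliography}{99}

\bibitem[Alon et~al.(2004)]{AGK}
\textsc{Alon, N.}, \textsc{Gutin, G.} and \textsc{Krivelevich, M.} (2004).
Algorithms with large domination ratio.
\textit{J. Algorithms} \textbf{50} 118--131.

\bibitem[Alon et~al.(1995)]{AYZ}
\textsc{Alon, N.}, \textsc{Yuster, R.} and \textsc{Zwick, U.} (1995).
Color-coding.
\textit{J. ACM} \textbf{42} 844--856.

\bibitem[Chatterjee(2007)]{Chatterjee}
\textsc{Chatterjee, S.} (2007).
Stein's method for concentration inequalities.
\textit{Probab. Theory Related Fields} \textbf{138} 305--321.

\bibitem[Cygan et~al.(2015)]{Cygan}
\textsc{Cygan, M.}, \textsc{Fomin, F.~V.}, \textsc{Kowalik, {\L}.}, \textsc{Lokshtanov, D.}, \textsc{Marx, D.}, \textsc{Pilipczuk, M.}, \textsc{Pilipczuk, M.} and \textsc{Saurabh, S.} (2015).
\textit{Parameterized Algorithms}. Springer.

\bibitem[D\"umbgen and Nordhausen(2022)]{DN}
\textsc{D\"umbgen, L.} and \textsc{Nordhausen, K.} (2022).
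Approximating symmetrized estimators of scatter via balanced incomplete $U$-statistics.
arXiv:2208.09426.

\bibitem[Edmonds and Karp(1972)]{EK}
\textsc{Edmonds, J.} and \textsc{Karp, R.~M.} (1972).
Theoretical improvements in algorithmic efficiency for network flow problems.
\textit{J. ACM} \textbf{19} 248--264.

\bibitem[Feller(1945)]{Feller}
\textsc{Feller, W.} (1945).
The fundamental limit theorems in probability.
\textit{Bull. Amer. Math. Soc.} \textbf{51} 800--832.

\bibitem[Glover and Punnen(1997)]{GP}
\textsc{Glover, F.} and \textsc{Punnen, A.~P.} (1997).
The travelling salesman problem: new solvable cases and linkages with the development of approximation algorithms.
\textit{J. Oper. Res. Soc.} \textbf{48} 502--510.

\bibitem[Gutin and Patel(2016)]{GPa}
\textsc{Gutin, G.} and \textsc{Patel, V.} (2016).
Parameterized traveling salesman problem: beating the average.
\textit{SIAM J. Discrete Math.} \textbf{30} 220--238.

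\bibitem[Gutin and Yeo(2002)]{GY}
\textsc{Gutin, G.} and \textsc{Yeo, A.} (2002).
Polynomial approximation algorithms for the TSP and the QAP with a factorial domination number.
\textit{Discrete Appl. Math.} \textbf{119} 107--116.

\bibitem[Gutin et~al.(2002)]{GYZ}
\textsc{Gutin, G.}, \textsc{Yeo, A.} and \textsc{Zverovich, A.} (2002).
Traveling salesman should not be greedy: domination analysis of greedy-type heuristics for the TSP.
\textit{Discrete Appl. Math.} \textbf{117} 81--86.

\bibitem[Held and Karp(1962)]{HK}
\textsc{Held, M.} and \textsc{Karp, R.~M.} (1962).
A dynamic programming approach to sequencing problems.
\textit{J. Soc. Indust. Appl. Math.} \textbf{10} 196--210.

\bibitem[Hoeffding(1951)]{Hoeffding}
\textsc{Hoeffding, W.} (1951).
A combinatorial central limit theorem.
\textit{Ann. Math. Statist.} \textbf{22} 558--566.

\bibitem[Impagliazzo et~al.(2001)]{IPZ}
\textsc{Impagliazzo, R.}, \textsc{Paturi, R.} and \textsc{Zane, F.} (2001).
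Which problems have strongly exponential complexity?
\textit{J. Comput. System Sci.} \textbf{63} 512--530.

\bibitem[Jansen et~al.(2019)]{JKN}
\textsc{Jansen, B.~M.~P.}, \textsc{Kozma, L.} and \textsc{Nederlof, J.} (2019).
Hamiltonicity below Dirac's condition.
In \textit{Graph-Theoretic Concepts in Computer Science (WG 2019)} 27--39. Springer.

\bibitem[Karp(1979)]{Karp}
\textsc{Karp, R.~M.} (1979).
A patching algorithm for the nonsymmetric traveling-salesman problem.
\textit{SIAM J. Comput.} \textbf{8} 561--573.

\bibitem[K\"uhn et~al.(2016)]{KOP}
\textsc{K\"uhn, D.}, \textsc{Osthus, D.} and \textsc{Patel, V.} (2016).
A domination algorithm for $\{0,1\}$-instances of the travelling salesman problem.
\textit{Random Structures Algorithms} \textbf{48} 427--453.

\bibitem[Kuhn(1955)]{Kuhn}
\textsc{Kuhn, H.~W.} (1955).
The Hungarian method for the assignment problem.
\textit{Naval Res. Logist. Quart.} \textbf{2} 83--97.

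\bibitem[Naor et~al.(1995)]{NSS}
\textsc{Naor, M.}, \textsc{Schulman, L.~J.} and \textsc{Srinivasan, A.} (1995).
Splitters and near-optimal derandomization.
In \textit{Proc. 36th IEEE Symposium on Foundations of Computer Science} 182--191.

\bibitem[Punnen et~al.(2003)]{PMK}
\textsc{Punnen, A.~P.}, \textsc{Margot, F.} and \textsc{Kabadi, S.~N.} (2003).
TSP heuristics: domination analysis and complexity.
\textit{Algorithmica} \textbf{35} 111--127.

\bibitem[Sahni and Gonzalez(1976)]{SG}
\textsc{Sahni, S.} and \textsc{Gonzalez, T.} (1976).
P-complete approximation problems.
\textit{J. ACM} \textbf{23} 555--565.

\end{thebibliography}

\end{document}
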